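\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\SL{{\rm SL}}
\def\Pic{{\rm Pic}}
\def\e{{\mathbf e}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}

\begin{document}

\title[Non--triviality of Stark--Heegner points]{Non--triviality and
distribution of Stark--Heegner points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Stark--Heegner points are $p$--adic points on an elliptic curve, defined by
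Darmon \cite{Dar} to take the place of Heegner points over a real quadratic
field. For Heegner points, the non--vanishing of infinitely many character
components was conjectured by Mazur \cite{Maz} and proved by Cornut and
Vatsal \cite{Cor}, \cite{Vat}. We settle the corresponding question for
Stark--Heegner points. For every real quadratic field satisfying Darmon's
hypothesis at an odd prime $p$, and for every integer $d\geq 1$, there are
infinitely many ring class characters of order divisible by $d$ whose
Stark--Heegner point is non--zero (Theorem \ref{main} and Corollary
\ref{orders}). Earlier criteria apply only to quadratic characters. We obtain
characters of large order also for almost all discriminants in the families
$(t^2-4)/v^2$ (Corollary \ref{horizontal}). Finally, we prove that the
logarithms of all Stark--Heegner points, ordered by the length of the
associated closed geodesic, have an absolutely continuous limit distribution,
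which under mild hypotheses is the Haar measure of a lattice (Theorem
\ref{limitlaw}). In particular, $100\%$ of these points have infinite order.
The results are unconditional. They neither use nor establish the conjectured
algebraicity of the points.

\section{Stark--Heegner points}

Let $E/\Q$ be an elliptic curve of conductor $N=pM$, where $p$ is an odd
prime not dividing $M$. Let $f(z)=\sum \alpha_n \e(nz)$ be its newform, where
$\e(z)=e^{2\pi i z}$. Then $\alpha_p=\pm1$, and $E$ has no complex
multiplication. We fix a sign $w=\pm 1$ and put
$$ \omega=2\pi i f(z)\,dz, \qquad \eta=\Omega^{-1}(\omega+w\,\overline\omega),
\qquad I\{r,s\}=\int_r^s\eta $$
for $r,s\in\P^1(\Q)$. By the Manin--Drinfeld theorem, the period $\Omega$ can
be chosen so that the values of $I$ generate $\Z$.

We write $K_p$ for the unramified quadratic extension of $\Q_p$, and
$\cH=K_p\smallsetminus\Q_p$. We fix embeddings of $\overline\Q$ in $\C$ and in
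$\overline\Q_p$. The symbol $\log$ denotes the branch of the $p$--adic
logarithm that vanishes at the Tate period of $E$.

\subsection{Measures}

Let $\Gamma\subset\SL_2(\Z[1/p])$ be the group of matrices whose lower left
entry is divisible by $M$. We use two results of \cite{Dar}, in the form of
Propositions 1.3 and 1.5 of \cite{BD}; see also \S 2 of \cite{LMH}.

First, there are $\Z$--valued measures $\mu\{r,s\}$ of total mass zero on
$\P^1(\Q_p)$, with $\mu\{r,s\}+\mu\{s,t\}=\mu\{r,t\}$, such that
\begin{equation}\label{mu}
\begin{split}
\mu\{\gamma r,\gamma s\}(\gamma U)&=\mu\{r,s\}(U) \qquad (\gamma\in\Gamma),\\
\mu\{r,s\}(p^{-k}\Z_p)&=\alpha_p^k\, I\{p^kr,p^ks\} \qquad (k\in\Z).
\end{split}
\end{equation}
The second formula follows from its case $k=0$, by $\Gamma$--invariance and
the fact that $f$ has Atkin--Lehner eigenvalue $-\alpha_p$ at $p$.

\begin{defn} Let $m$ be a bounded measure of total mass zero on $\P^1(\Q_p)$,
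with values in a finite extension of $K_p$. A {\em potential} of $m$ is a
function $\Phi$ on $\cH$ such that
\begin{equation}\label{potential}
\Phi(z)-\Phi(z_0)=\int_{\P^1(\Q_p)}\log\left(\frac{x-z}{x-z_0}\right)dm(x)
\qquad (z,z_0\in\cH).
\end{equation}
\end{defn}

Second, one can choose potentials $F\{r,s\}:\cH\to K_p$ of the measures
$\mu\{r,s\}$, in a unique way, so that
\begin{equation}\label{F}
F\{r,s\}+F\{s,t\}=F\{r,t\}, \qquad
F\{\gamma r,\gamma s\}(\gamma z)=F\{r,s\}(z)
\end{equation}
for all $\gamma\in\Gamma$. These are Darmon's indefinite integrals.

\subsection{Quadratic forms}

We call a positive discriminant $D$ {\em admissible} if $(D/p)=-1$ and
$(D/q)=1$ for all primes $q\mid M$. Let $\cO_D$ be the order of discriminant
$D$, and choose a square root $\sqrt D\in K_p$. Let $\cF_D$ be the set of
primitive integral forms $Q=(A,B,C)$ of discriminant $D$ with $M\mid A$.
Since $(D/p)=-1$, such a form has $p\nmid A$. Its root
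$\tau_Q=(-B+\sqrt D)/2A$ lies in $\cH$, and is fixed by the matrices
\begin{equation}\label{automorph}
\begin{pmatrix} (t-Bv)/2 & -Cv \\ Av & (t+Bv)/2\end{pmatrix}\in\Gamma_0(M),
\qquad t^2-Dv^2=4.
\end{equation}
Let $\gamma_Q$ be the matrix given by the least positive solution $(t,v)$.
The {\em Stark--Heegner point} $P_Q\in E(K_p)\otimes\Q$ is the element that
corresponds to
$$ J_Q=F\{\infty,\gamma_Q\infty\}(\tau_Q) $$
under the isomorphism $E(K_p)\otimes\Q\cong K_p$ induced by Tate's
uniformization and $\log$. It depends only on the $\Gamma_0(M)$--class of
$Q$. We say that it has infinite order when $J_Q\neq0$.

An {\em orientation} is a class $\beta$ modulo $2M$ with $\beta^2\equiv D$
modulo $4M$. The $\Gamma_0(M)$--classes of forms in $\cF_D$ with
$B\equiv\beta$ modulo $2M$ are in bijection with the narrow class group
$\Pic^+(\cO_D)$, cf.~\S I.1 of \cite{GKZ}. A form with $A>0$ corresponds to the
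class of the lattice $\Z+\Z\tau_Q$. For a character $\chi$ of
$\Pic^+(\cO_D)$, that is, a ring class character, we put
$$ P_\chi=\sum_Q P_Q\otimes\chi(Q)\in E(K_p)\otimes\overline\Q, \qquad
J_\chi=\sum_Q\chi(Q)J_Q\in\overline\Q_p, $$
where $Q$ runs over these classes. We do not require $\chi$ to be primitive.
Clearly $J_\chi\neq0$ implies $P_\chi\neq0$, and we have
\begin{equation}\label{inversion}
J_Q=\frac{1}{|\Pic^+(\cO_D)|}\sum_\chi\chi(Q)^{-1}J_\chi .
\end{equation}
All our statements hold for each choice of $w$, of $\sqrt D$, and of the
orientation.

\subsection{The question of non--triviality}

Darmon conjectures that the $P_Q$ come from points over the narrow ring class
field of $\cO_D$ that satisfy a reciprocity law, and that, for $\chi$ of the
appropriate sign, $P_\chi\neq 0$ exactly when $L'(E/K,\chi,1)\neq0$, where
$K=\Q(\sqrt D)$.

For genus characters, the rationality of $P_\chi$ and this criterion were
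proved by Bertolini and Darmon \cite{BD}; see also \cite{Mok}. Longo, Martin
and Hu \cite{LMH} extended them to ramified quadratic characters. In these
cases the $L$--function is a product of two quadratic twists, so the question
becomes one of simultaneous non--vanishing, for which see the recent preprints
\cite{OAI}, \cite{Dia}. For characters of higher order, the points $P_\chi$
are related to Selmer classes in \cite{DR}, \cite{BSV}. To our knowledge,
their non--vanishing has been known only in numerical examples, such as those
of \cite{DP}. The method of Cornut and Vatsal works in an anticyclotomic
tower, which a real quadratic field does not possess.

Our starting point is an idea of Caeiro and Darmon \cite{CD}. They observed
that, for discriminants $t^2\pm4$, the principal Stark--Heegner point is the
value of one analytic function at the fundamental unit, and they used the
zeros of this function to study the class number one problem. We apply this
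idea to many ideal classes at once, and we prove an independence statement for
the functions that arise. Comparisons of closed geodesics with geodesics
joining two cusps also occur, for archimedean periods, in \cite{AY} and
\cite{CN}.

\section{Period functions}

We begin with a form of the injectivity of the $p$--adic Poisson transform,
cf.~\cite{Tei}.

\begin{lem}\label{isolated}
Let $\Phi$ be a potential of $m$. Near each point of $\cH$, the function
$\Phi$ is given by a convergent power series. If $m\neq0$, none of these
series is constant, and $\Phi$ has finitely many zeros in each compact subset
of $\cH$.
\end{lem}

\proof
Fix $z_0\in\cH$. The map $y(x)=1/(x-z_0)$ is a homeomorphism of $\P^1(\Q_p)$
onto a compact subset of $K_p$. For $z$ near $z_0$, formula \eqref{potential}
gives
$$ \Phi(z)=\Phi(z_0)-\sum_{n\geq1}\frac{(z-z_0)^n}{n}\int y^n\,dm. $$
If this series is constant, then $m$ annihilates all polynomials in $y$,
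because its total mass is zero. Polynomials are uniformly dense in the
continuous $K_p$--valued functions on a compact subset of $K_p$ \cite{Kap}, so
$m=0$. Thus for $m\neq 0$ the zeros of $\Phi$ have no accumulation point in
$\cH$.
\endproof

For integers $a$ and $c>0$, with $c=p^kc'$ and $p\nmid c'$, we define a
function on $\cH$ and a cusp form on the complex upper half plane by
\begin{equation}\label{pair}
\Phi_{a,c}(z)=F\left\{\infty,\frac ac\right\}\left(\frac{z+a}{c}\right),
\qquad f_{a,c}(z)=\frac1{c'}\,f\left(\frac{z+a}{c'}\right).
\end{equation}
Both are unchanged when $a$ is replaced by $a+c$. We show that any linear
relation among the $\Phi_{a,c}$ also holds among the $f_{a,c}$.

We use a theorem of Vaserstein \cite{Vas} (see also \cite{Lie}): {\em for
every integer $L\geq1$, the upper and lower unipotent matrices with
off--diagonal entry in $L\Z[1/p]$ generate a subgroup of finite index of
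$\SL_2(\Z[1/p])$.} It plays here the role that the congruence subgroup
property plays in the proof of Ihara's lemma.

\begin{prop}\label{independence}
Let $(a_i,c_i)$ be finitely many pairs as above, with all the $c_i$ of the
same $p$--adic valuation $k$, and let $\lambda_i\in\overline\Q$. If
$\sum\lambda_if_{a_i,c_i}\neq0$, then $\sum\lambda_i\Phi_{a_i,c_i}$ has
finitely many zeros in each compact subset of $\cH$.
\end{prop}

\proof
Put $g_i(z)=(z+a_i)/c_i$, and define bounded $\overline\Q$--valued measures by
$$ m\{r,s\}(U)=\sum_i\lambda_i\,\mu\{g_ir,g_is\}(g_iU). $$
The kernel in \eqref{potential} is unchanged when an affine map is applied to
$x$, $z$ and $z_0$. Hence $\sum\lambda_i\Phi_{a_i,c_i}$ is a potential of
$m\{\infty,0\}$. By Lemma \ref{isolated}, it is enough to show that
$m\{\infty,0\}\neq0$. Suppose that it vanishes.

Let $\Gamma'$ be the principal congruence subgroup of $\SL_2(\Z[1/p])$ of
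level $L=M\prod c_i'$. Then $g_i\Gamma'g_i^{-1}\subset\Gamma$ for all $i$, so
that $m\{\gamma r,\gamma s\}=\gamma_*m\{r,s\}$ for $\gamma\in\Gamma'$. It
follows that
$$ \Delta=\{\gamma\in\Gamma' : m\{\infty,\gamma\infty\}=0\} $$
is a subgroup. It contains the stabilizer of $\infty$ in $\Gamma'$. It also
contains the stabilizer of $0$, since for $\gamma0=0$ we have
$$ m\{\infty,\gamma\infty\}=m\{\infty,0\}+\gamma_*m\{0,\infty\}=0. $$
By Vaserstein's theorem, $\Delta$ has finite index in $\SL_2(\Z[1/p])$.

Now put $h_i(z)=(z+a_i)/c_i'$ and $\theta=\sum\lambda_ih_i^*\eta$. Since
$g_i\Z_p=p^{-k}\Z_p$, formula \eqref{mu} gives
$$ m\{r,s\}(\Z_p)=\alpha_p^k\int_r^s\theta . $$
Let $\Delta_0$ be the intersection of $\Delta$ with the principal congruence
subgroup $\Gamma(pL)$ of $\SL_2(\Z)$. It has finite index in $\SL_2(\Z)$. On
the compactified quotient $X$ of the upper half plane by $\Delta_0$, the form
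$\theta$ is the sum of a holomorphic and an antiholomorphic differential. The
paths from $\infty$ to $\gamma\infty$, for $\gamma\in\Delta_0$, generate
$H_1(X,\Z)$, so all periods of $\theta$ vanish. Therefore $\theta=0$. But the
holomorphic part of $\theta$ is
$2\pi i\,\Omega^{-1}\sum\lambda_if_{a_i,c_i}(z)\,dz$, which is non--zero by
hypothesis.
\endproof

\section{Geodesics near the cusp}

For an integer $v\geq1$, let $\cD_v$ be the set of admissible discriminants
$D$ such that $Dv^2+4=t^2$ for a positive integer $t$. Every admissible
discriminant lies in some $\cD_v$. As $D$ grows in $\cD_v$, the closed
geodesic of a form with bounded first coefficient spends all but a bounded
part of its length in one excursion into the cusp $\infty$. We put
$$ z_D=\frac{-t+v\sqrt D}{2}\in\cH. $$

\begin{lem}\label{cusp}
The points $z_D$, for $D\in\cD_v$, are distinct and lie in a compact subset of
$\cH$. For each $D\in\cD_v$ there is an integer $n_D\geq1$ such that, for all
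$Q=(A,B,C)\in\cF_D$ with $A>0$,
\begin{equation}\label{value}
n_DJ_Q=\Phi_{a,Av}(z_D), \qquad a=(t-Bv)/2.
\end{equation}
\end{lem}

\proof
The trace of $z_D$ is $-t$, which determines $D$. All the $z_D$ lie in the set
of $z\in K_p$ with $|z|_p\leq1$ and $|z-\bar z|_p=|v|_p$, which is compact and
disjoint from $\Q_p$.

The matrix \eqref{automorph} attached to $(t,v)$ is $\gamma_Q^{n_D}$, for an
exponent independent of $Q$. It sends $\infty$ to $a/Av$. Since $\gamma_Q$
fixes $\tau_Q$, the relations \eqref{F} give
$n_DJ_Q=F\{\infty,a/Av\}(\tau_Q)$. Finally, $\tau_Q=(z_D+a)/Av$.
\endproof

\subsection{Finiteness}

The case $M=v=R=1$ of the next statement is essentially the observation of
\cite{CD} recalled above.

\begin{thm}\label{finite}
Fix $v$ and $R$. For all but finitely many $D\in\cD_v$, the points $P_Q$ with
$Q=(A,B,C)\in\cF_D$ and $0<A\leq R$ have infinite order, and two of them are
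equal only if they have the same $A$ and the same $B$ modulo $2A$.
\end{thm}

\proof
Write $v=p^kv'$ with $p\nmid v'$. Since $p\nmid A$, the integers $c=Av$ all
have valuation $k$, and $c'=Av'$. The first term in the Fourier expansion of
$f_{a,c}$ is $\e(a/c')\e(z/c')/c'$. Thus $f_{a,c}$ is non--zero, and it
determines $c'$ and the class of $a$ modulo $c'$. For a given $D$, and $a$ as
in \eqref{value}, these data determine $A$ and the class of $B$ modulo $2A$.

Only finitely many functions $\Phi_{a,Av}$ occur with $A\leq R$. By
Proposition \ref{independence} and Lemma \ref{cusp}, each of them vanishes at
only finitely many $z_D$. The same holds for the difference of any two whose
associated cusp forms are distinct. The result follows from \eqref{value}.
\endproof

\subsection{Varying the field}

\begin{cor}\label{horizontal}
Fix $n\geq1$, and fix $v$ with $\cD_v\neq\emptyset$. For all $D$ in a subset of
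$\cD_v$ of relative density one, there is a character $\chi$ of
$\Pic^+(\cO_D)$ of order greater than $n$ with $J_\chi\neq0$.
\end{cor}

\proof
Fix a prime $\ell\nmid6Nv$, and consider those $D\in\cD_v$ with
$(D/\ell)=1$. Given an orientation $\beta$, choose $B\equiv\beta$ modulo $2M$
with $B^2\equiv D$ modulo $4M\ell^{n!}$. There are forms $Q=(M,B,*)$ and
$Q'=(M\ell^{n!},B,*)$ in $\cF_D$. Their classes differ by the $n!$--th power
of the class of the ideal $\Z\ell+\Z(-B+\sqrt D)/2$. If every $\chi$ with
$J_\chi\neq0$ has order at most $n$, then $J_Q=J_{Q'}$ by \eqref{inversion}.
By Theorem \ref{finite}, this happens for finitely many $D$.

The integers $t>2$ that correspond to elements of $\cD_v$ are described by
congruences modulo $8Nv^2$. The condition $(D/\ell)=1$ holds for $(\ell-3)/2$
classes of $t$ modulo $\ell$, a proportion at least $1/5$. Hence the $D$ for
which it fails at each of $j$ given primes $\ell$ have relative density at
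most $(4/5)^j$. We let $j$ tend to infinity.
\endproof

\section{Ring class characters}

We now fix a real quadratic field $K\subset K_p$ whose discriminant $D_K$ is
admissible, and a prime $\ell\nmid2ND_K$. The group
$$ T=(\cO_K/\ell\cO_K)^\times/\F_\ell^\times $$
is cyclic of order $\ell-(D_K/\ell)$. Let $\cO'$ be an order of $K$ of
conductor prime to $\ell$, and let $\cO=\Z+\ell\cO'$. For $x\in\cO'$ prime to
$\ell$, the lattices ${\mathfrak a}_x=\Z x+\ell\cO'$ satisfy
${\mathfrak a}_x{\mathfrak a}_y={\mathfrak a}_{xy}$ and ${\mathfrak a}_1=\cO$.
Their classes define a homomorphism
$$ \iota:T\longrightarrow\Pic^+(\cO). $$
For a character $\chi$ of $\Pic^+(\cO)$, the character $\chi\circ\iota$
describes the ramification of $\chi$ at $\ell$. As in \cite{Vat}, we detect it
by a weighted sum over the sublattices of index $\ell$ of a fixed lattice.

\begin{thm}\label{main}
Let $\xi$ be a non--trivial character of $T$. There are infinitely many orders
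$\cO\subset K$, of conductor prime to $N$ and exactly divisible by $\ell$,
for which $\Pic^+(\cO)$ has a character $\chi$ with
$$ \chi\circ\iota=\xi \qquad\text{and}\qquad J_\chi\neq0. $$
\end{thm}

\proof
We first construct the orders. Choose a unit $\varepsilon>1$ of norm one in
$\Z+\ell\cO_K$, and write $\varepsilon^n=(t_n+y_n\sqrt{D_K})/2$. Then
$\ell\mid y_1$ and $y_1\mid y_n$. Let $\ell v$ be the largest divisor of $y_1$
composed of primes dividing $N\ell$. We consider the $n\geq1$ such that
\begin{equation}\label{goodn}
y_n/\ell v \ \text{ is prime to } N\ell .
\end{equation}
There are infinitely many of them: if $\varepsilon^n\equiv\varepsilon$ modulo
$N\ell^2v\,\cO_K$, then $y_n/\ell v\equiv y_1/\ell v$ modulo $N\ell$. For such
an $n$, put
$$ D'=D_K\,(y_n/\ell v)^2,\qquad D=\ell^2D',\qquad \sqrt D=\ell\sqrt{D'}, $$
and let $\cO'=\cO_{D'}$, $\cO=\cO_D$. Both discriminants are admissible, and
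$t_n^2-Dv^2=4$. Thus $D\in\cD_v$, with $v$ independent of $n$. We prove that
all but finitely many of these orders $\cO$ have the required property.

Given an orientation $\beta$ for $D$, choose $B$ with $\ell B\equiv\beta$
modulo $2M$. Then $C=(B^2-D')/4M$ is an integer, and $(M,B,C)\in\cF_{D'}$. Let
$\tau$ be the root of this form, and let $\Lambda=\Z+\Z\tau$. This is an
invertible $\cO'$--ideal. The forms
\begin{align*}
Q_\infty&=(M,\ \ell B,\ \ell^2C),\\
Q_j&=(\ell^2M,\ \ell(B-2Mj),\ Mj^2-Bj+C) \qquad (0\leq j<\ell)
\end{align*}
have discriminant $D$, orientation $\beta$, and roots $\ell\tau$ and
$(\tau+j)/\ell$. Up to rational factors, their lattices are the $\ell+1$
sublattices of index $\ell$ in $\Lambda$,
$$ \Lambda_\infty=\Z+\Z\ell\tau,\qquad \Lambda_j=\Z\ell+\Z(\tau+j). $$

The form $Q_\infty$ is primitive, and $Q_j$ is primitive unless $\ell$ divides
$Mj^2-Bj+C$. There are two such exceptional $j$ if $\ell$ splits in $K$, and
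none if it is inert. They correspond to the $\cO'$--stable lines in
$\Lambda/\ell\Lambda$, which is a free module of rank one over
$\cO'/\ell\cO'$. The group $T$ acts simply transitively on the other lines,
and ${\mathfrak a}_x\Lambda_\infty=x\Lambda_\infty+\ell\Lambda$. Hence there
is a bijection $j\mapsto x_j$, from the non--exceptional indices
$0\leq j<\ell$ onto $T\smallsetminus\{1\}$, such that the class of $Q_j$ is
$\iota(x_j)$ times the class of $Q_\infty$.

Put $\lambda_j=\xi(x_j)$ for non--exceptional $j$, and $\lambda_j=0$
otherwise. Omitting the exceptional terms, we form
$$ S=J_{Q_\infty}+\sum_j\lambda_jJ_{Q_j}. $$
By \eqref{inversion} and the orthogonality of the characters of $T$,
$$ S=\frac{|T|}{|\Pic^+(\cO)|}\sum_{\chi\circ\iota=\xi}
\chi(Q_\infty)^{-1}J_\chi . $$
It therefore suffices to show that $S\neq0$ for all but finitely many $n$.

With $a=(t_n-\ell Bv)/2$, Lemma \ref{cusp} gives $n_DS=\Phi(z_D)$, where
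\begin{equation}\label{combination}
\Phi=\Phi_{a,Mv}+\sum_{j=0}^{\ell-1}\lambda_j\,\Phi_{a+M\ell vj,\,M\ell^2v}.
\end{equation}
This function depends only on the class of $a$ modulo $M\ell^2v$ and on the
vector $(\lambda_j)$. So only finitely many functions $\Phi$ occur as $n$ and
$\beta$ vary. By Proposition \ref{independence} and Lemma \ref{cusp}, it
remains to check that the corresponding combination of the forms $f_{a,c}$ is
non--zero.

Write $v=p^kv'$ with $p\nmid v'$, and $c'=M\ell^2v'$. For $q$ prime to $\ell$,
the form $f_{a,Mv}$ does not contribute to the coefficient of $\e(qz/c')$.
This coefficient is therefore
\begin{equation}\label{coefficient}
\frac{\alpha_q}{c'}\;\e\!\left(\frac{qa}{c'}\right)
\sum_{j=0}^{\ell-1}\lambda_j\,\e\!\left(\frac{qp^kj}{\ell}\right).
\end{equation}
The function $j\mapsto\lambda_j$ is not constant. If $\ell$ splits, it has two
zeros and $\ell-2$ non--zero values. If $\ell$ is inert, it takes the distinct
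values $\xi(x)$ and $\xi(x^2)$, where $x$ is a generator of $T$, of order
$\ell+1\geq4$. Hence the sum in \eqref{coefficient} is non--zero for all $q$
in some non--zero class modulo $\ell$. Since $E$ has no complex
multiplication, the primes $q$ with $\alpha_q=0$ have density zero
\cite{Ser}. By Dirichlet's theorem, that class contains a prime $q$ with
$\alpha_q\neq0$, and for this $q$ the coefficient \eqref{coefficient} does not
vanish.
\endproof

\begin{cor}\label{orders}
Let $K$ be a real quadratic field in which $p$ is inert and all the primes
dividing $M$ split. For every $d\geq1$ there are infinitely many ring class
characters $\chi$ of $K$, of conductor prime to $N$ and of order divisible by
$d$, such that $P_\chi\neq0$.
\end{cor}

\proof
Take a prime $\ell\equiv1$ modulo $2dND_K$. It splits in $K$, so $T$ has a
character $\xi$ of order $\ell-1$. The character $\chi$ of Theorem \ref{main}
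has order divisible by $\ell-1$, hence by $d$. As $\ell$ grows these orders
are unbounded, so we obtain infinitely many distinct characters of the Galois
group of $K$.
\endproof

\begin{rem} {\em If Darmon's conjectures hold, Corollary \ref{orders} implies
that the Stark--Heegner points of any one such field $K$ generate a group of
infinite rank, and that $L'(E/K,\chi,1)\neq0$ for the characters obtained. Our
argument does not control the exact order of $\chi$, nor its ramification away
from $N\ell$.} \end{rem}

\section{Distribution}

We now consider all admissible discriminants together. Let ${\mathcal X}(x)$
be the finite set of pairs consisting of a $\Gamma_0(M)$--class of forms
$Q\in\cF_D$, with $D$ admissible and ${\rm Tr}\,\gamma_Q\leq x$, and a choice
of $\sqrt D\in K_p$. Ordering by the trace is the same as ordering by the
length of the closed geodesic.

For archimedean periods of cusp forms, Constantinescu and Nordentoft \cite{CN}
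proved non--vanishing for $100\%$ of closed geodesics by showing that most
periods are large. The numbers $J_Q$ stay in a compact set. We study them by
realizing them as values of a class function on a profinite group.

\subsection{A compact extension}

Let $G$ be the closure of $\Gamma_0(M)$ in $\prod_{q\mid N}\SL_2(\Z_q)$, taken
modulo $\pm1$. By strong approximation,
$$ G=\Big(\SL_2(\Z_p)\times\prod_{q\mid M}G_q\Big)\Big/\pm1, $$
where $G_q\subset\SL_2(\Z_q)$ consists of the matrices with lower left entry
in $M\Z_q$. Let $\cH_0\subset\cH$ be the compact open set of integers of $K_p$
whose reduction is not in $\F_p$. The group $G$ acts on $\cH_0$ through its
factor at $p$. This action is transitive, since ${\rm GL}_2(\Z_p)$ is
transitive and the determinant on a stabilizer is the norm map on the units of
$K_p$, which is onto $\Z_p^\times$.

Let $\cM$ be the compact module of $\Z_p$--valued measures of total mass zero
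on $\P^1(\Q_p)$, with the weak topology. Consider the functions
$\phi:\cH_0\to K_p$ that are restrictions of a potential of some
$m_\phi\in\cM$. By Lemma \ref{isolated}, $\phi$ determines $m_\phi$. For fixed
$z_0\in\cH_0$, the integral \eqref{potential} is a continuous injection of
$\cM$ into the space of continuous functions on $\cH_0$ with the uniform norm.
Thus $\phi\mapsto(\phi(z_0),m_\phi)$ identifies our functions topologically
with $K_p\times\cM$. The group $G$ acts on them continuously, by the
isometries $(g\phi)(z)=\phi(g^{-1}z)$, and $m_{g\phi}=g_*m_\phi$.

For $\gamma\in\Gamma_0(M)$, let $\kappa(\gamma)$ be the restriction of
$F\{\infty,\gamma\infty\}$ to $\cH_0$. By \eqref{F},
$$ \kappa(\gamma\delta)=\kappa(\gamma)+\gamma\kappa(\delta). $$
The closed $\Z_p$--module $\cA$ generated by the $\kappa(\gamma)$ is therefore
stable under $G$. Since $\Gamma_0(M)$ is finitely generated, the ultrametric
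inequality shows that $\cA$ is bounded. Hence it is a pro--$p$ group.

Let $\cG$ be the closure of the image of $\Gamma_0(M)/\pm1$ in the profinite
group $\cA\rtimes G$, under $\gamma\mapsto(\kappa(\gamma),\gamma)$. We have an
exact sequence
$$ 0\longrightarrow\cN\longrightarrow\cG\longrightarrow G\longrightarrow1, $$
where $\cN$ is a closed $G$--stable submodule of $\cA$.

\begin{lem}\label{kernel}
The module $\cN$ contains a function $\phi$ with $m_\phi\neq0$. If the Galois
module $E[p]$ is irreducible and $p\nmid\varphi(M)$, then $\cN=\cA$.
\end{lem}

\proof
The numbers $m_\phi(\Z_p)$, for $\phi\in\cN$, form an ideal ${\mathfrak b}$ of
$\Z_p$. The map $(\phi,g)\mapsto m_\phi(\Z_p)$ modulo ${\mathfrak b}$ descends
from $\cG$ to a continuous function on $G$. By \eqref{mu}, its value at
$\gamma\in\Gamma_0(M)$ is $I\{\infty,\gamma\infty\}$. It is thus a
homomorphism on the closure of $\Gamma_0(N)$. This closure is open in $G$, so
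its commutator subgroup is open, and it has no non--zero continuous
homomorphism to $\Z_p$. If ${\mathfrak b}$ were zero, the harmonic form
$\eta\neq0$ would have no periods on $X_0(N)$. This proves the first
assertion.

Assume now that $E[p]$ is irreducible. We claim that ${\mathfrak b}=\Z_p$.
Otherwise $I\{\infty,\gamma\infty\}$ is divisible by $p$ for all $\gamma$ in a
principal congruence subgroup $\Gamma(N')$, with $N\mid N'$. The non--zero
function $u(r)=I\{\infty,r\}$ modulo $p$ is then invariant under $\Gamma(N')$.
For a prime $q\equiv1$ modulo $N'$ we have the Hecke relation
$$ \alpha_q\,u(r)=u(qr)+\sum_{b=0}^{q-1}u\left(\frac{r+bN'}{q}\right), $$
and all the cusps on the right are equivalent to $r$ under $\Gamma(N')$. So
$\alpha_q\equiv q+1\equiv2$ modulo $p$. By Chebotarev's theorem, the Galois
group of $\Q(\e(1/N'))$ acts on $E[p]$ by unipotent elements. Its space of
fixed vectors is non--zero and Galois stable, hence is all of $E[p]$. The
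Galois group of $\Q$ then acts through an abelian quotient, and preserves the
two eigenlines of complex conjugation. This contradiction proves the claim.

Next, the map $\cN\to\cM$ is onto. The argument is the computation of Iwahori
invariants in the Steinberg representation, cf.~\cite{BL}. Let $P$ be the
pro--$p$ group of matrices in $\SL_2(\Z_p)$ that are upper unipotent modulo
$p$. If the cokernel is non--zero, its Pontryagin dual has a $P$--invariant
element of order $p$. This is represented by a non--constant continuous
function $\psi:\P^1(\Q_p)\to\F_p$, annihilated by the $m_\phi$ with
$\phi\in\cN$, such that $g\psi-\psi$ is constant for all $g\in P$. Since $P$
is generated by elements that fix $0$ or $\infty$, these constants vanish. The
orbits of $P$ are $\Z_p$ and its complement. So $\psi$ differs by a constant
from a non--zero multiple of the indicator function of $\Z_p$, which
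contradicts ${\mathfrak b}=\Z_p$.

Every element of $\cA$ is therefore congruent to a constant modulo $\cN$. Thus
$G$ acts trivially on $\cA/\cN$, and $\kappa$ induces a continuous
homomorphism $G\to\cA/\cN$. It vanishes on the closure of the group of
integral translations, because these fix $\infty$. Hence it vanishes on the
factor $\SL_2(\Z_p)$, which is normally generated by its translations. For
$q\mid M$, the group $G_q$ is an extension of $\F_q^\times$ by a pro--$q$
group. If $p\nmid\varphi(M)$, it has no non--trivial pro--$p$ quotient. The
homomorphism is then zero, which means that $\cA=\cN$.
\endproof

\subsection{The limit law}

We use the Chebotarev theorem for closed geodesics \cite{Sar}: {\em if a
cofinite Fuchsian group maps onto a finite group $H$, then among its primitive
hyperbolic conjugacy classes, ordered by trace, those that map to a given
conjugacy class $C\subset H$ have density $|C|/|H|$.} The kernel need not be a
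congruence subgroup.

\begin{thm}\label{limitlaw}
As $x\to\infty$, the distribution of $J_Q$ over ${\mathcal X}(x)$ converges
weakly to a probability measure $\nu$ on $K_p$, which is invariant under
translation by a compact open subgroup $L\subset K_p$. If $E[p]$ is
irreducible and $p\nmid\varphi(M)$, then $\nu$ is the Haar measure of $L$.
\end{thm}

\proof
For $\tau\in\cH_0$, put $L=\{\phi(\tau):\phi\in\cN\}$. This compact subgroup
of $K_p$ is independent of $\tau$, because $G$ is transitive on $\cH_0$ and
preserves $\cN$. It thus contains all the values of every $\phi\in\cN$. By
Lemmas \ref{kernel} and \ref{isolated}, one of these functions has a
non--zero derivative at some point. Its image contains an open set, so $L$ is
open.

Let $G^\circ\subset G$ be the open set of elements with no scalar component.
Its complement has Haar measure zero. To the component
$\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ of $g\in G^\circ$
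at a prime $q\mid N$, attach a primitive form over $\Z_q$ proportional to
$(c,d-a,-b)$. It is unique up to a unit. Let $G^{\rm ad}\subset G^\circ$ be
defined by the following conditions. At $p$, the discriminant of this form is
a non--square unit. At each $q\mid M$, the discriminant is the square of a
unit, and the first coefficient lies in $M\Z_q$. The set $G^{\rm ad}$ is
non--empty, invariant under conjugation, and open and closed in $G^\circ$.
Each of its elements has two fixed points in $\cH_0$, which vary continuously.

By \eqref{automorph}, the map $Q\mapsto\gamma_Q$ is a bijection from the
$\Gamma_0(M)$--classes of forms in the sets $\cF_D$, with $D$ admissible, onto
the primitive hyperbolic classes of $\Gamma_0(M)/\pm1$ that lie in
$G^{\rm ad}$. The two choices of $\sqrt D$ give the two fixed points $\tau$ of
$\gamma_Q$, and $J_Q=\kappa(\gamma_Q)(\tau)$.

Given a bounded continuous real function $\Psi$ on $K_p$, define
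$\widetilde\Psi$ on $\cG$ by
$$ \widetilde\Psi(\phi,g)=\sum_{\tau\in\cH_0,\ g\tau=\tau}\Psi(\phi(\tau)) $$
for $g\in G^{\rm ad}$, and by zero otherwise. It is bounded, and continuous
outside a closed set of measure zero. It is also a class function: the
conjugate of $(\phi,g)$ by $(\phi',h)$ has first component
$\phi'+h\phi-hgh^{-1}\phi'$, whose value at $h\tau$ is $\phi(\tau)$ when
$g\tau=\tau$.

Applying the Chebotarev theorem to the finite quotients of $\cG$, we see that
the primitive hyperbolic classes are equidistributed in the space of conjugacy
classes of $\cG$. Hence
\begin{equation}\label{nu}
\lim_{x\to\infty}\frac1{|{\mathcal X}(x)|}\sum_{{\mathcal X}(x)}\Psi(J_Q)=
\frac{1}{2\,{\rm vol}(G^{\rm ad})}\int_\cG\widetilde\Psi ,
\end{equation}
where the Haar measures have total mass one. The right hand side defines
$\nu$.

Left translation by $\phi'\in\cN$ replaces $\phi(\tau)$ by
$\phi(\tau)+\phi'(\tau)$. For each $\tau$, evaluation at $\tau$ carries the
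Haar measure of $\cN$ to that of $L$. So the integral in \eqref{nu} is
unchanged when $\Psi$ is replaced by the average of its translates under $L$.
This is the invariance of $\nu$. Under the additional hypotheses we have
$\cN=\cA$, by Lemma \ref{kernel}. Then $\nu$ is supported on $L$, and must be
its Haar measure.
\endproof

\begin{cor}\label{almostall}
For every $E$ as above, the proportion of elements of ${\mathcal X}(x)$ whose
Stark--Heegner point has infinite order tends to one.
\end{cor}

\proof
The measure $\nu$ is invariant under an infinite group, so $\nu(\{0\})=0$.
Since $\{0\}$ is closed, weak convergence gives the result.
\endproof

\section{Examples}

We illustrate the statements with $E=X_0(11)$, so that $p=11$ and $M=1$.

\begin{ex} {\em The discriminant $t^2-4$ is admissible exactly when
$t\equiv0,\pm1,\pm5$ modulo $11$. By Theorem \ref{finite}, the principal point
has infinite order for all but finitely many such $t$. By Corollary
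\ref{horizontal}, for each $n$ almost all of these discriminants carry a
character of order greater than $n$ with $P_\chi\neq0$. Since $E[11]$ is
irreducible, Theorem \ref{limitlaw} shows that the numbers $J_Q$, over all
admissible discriminants, are uniformly distributed in a lattice of
$K_{11}$.} \end{ex}

\begin{ex} {\em Let $K=\Q(\sqrt2)$ and $\ell=7$, so that $T$ is cyclic of
order six. In the proof of Theorem \ref{main} we can take
$\varepsilon=99+70\sqrt2$, which gives $v=1$. Condition \eqref{goodn} holds
when $n$ is prime to $14$. For all but finitely many such $n$, and for each of
the five non--trivial characters $\xi$ of $T$, the order $\Z[\varepsilon^n]$
has a ring class character $\chi$ with $\chi\circ\iota=\xi$ and
$P_\chi\neq0$.} \end{ex}

\end{document}
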